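\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\opH}{\mathfrak{H}}
\newcommand{\opD}{\mathcal{D}}
\newcommand{\opT}{\mathcal{T}}
\newcommand{\Con}{\mathcal{B}}
\newcommand{\Well}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Sharp dispersion for the wave equation on the Engel group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that frequency-localised waves for the sub-Laplacian on the Engel group decay like $|t|^{-1}$ in the uniform norm, and that this rate is exact. To our knowledge, no sharp dispersive estimate was previously available on a stratified group of step higher than two. The proof rests on estimates for the quartic oscillators $-\partial_\theta^2+(\theta^2/2-\alpha)^2$ that are uniform in $\alpha$ and in the energy level. In particular we prove the conjecture of Helffer and L\'eautaud that each eigenvalue of this family has exactly one critical point, which is a nondegenerate minimum.
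\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and main results}
Let $\opL$ be a nonnegative self-adjoint operator on an $L^2$ space, and let $\chi\in C_c^\infty((0,\infty))$. A dispersive estimate for the associated wave equation is a bound
\begin{equation}\label{eq:disp}
\|\chi(\sqrt{\opL})\,e^{it\sqrt{\opL}}\|_{1\to\infty}\le C(1+|t|)^{-\sigma},\qquad t\in\RR .
\end{equation}
For the Laplacian on $\RR^d$ the best exponent is $\sigma=(d-1)/2$.

For a sub-Laplacian on a stratified group, the best exponent is not determined by the topological or the homogeneous dimension. Bahouri, G\'erard and Xu \cite{BGX} found that it is $1/2$ on every Heisenberg group, and that the Schr\"odinger equation does not disperse there at all. Del Hierro \cite{DH} showed that on groups of Heisenberg type it is half the dimension of the centre. Schr\"odinger equations on other groups of step two are treated in \cite{BFG}. These works use the explicit spectrum of the harmonic oscillator, which is not available in higher step.

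The smallest stratified group of step three is the Engel group $G=\RR_x\times\RR^3_y$, with product
\[
(x,y)(x',y')=(x+x',\,y_1+y_1',\,y_2+y_2'+xy_1',\,y_3+y_3'+xy_2'+x^2y_1'/2).
\]
Its homogeneous dimension is $7$, and its sub-Laplacian is
\[
\opL=-\partial_x^2-\bigl(\partial_{y_1}+x\,\partial_{y_2}+\tfrac12x^2\,\partial_{y_3}\bigr)^2 .
\]
Fourier analysis adapted to $\opL$ was developed in \cite{BBGL}, the semiclassical Schr\"odinger dynamics was studied in \cite{Ben}, and a sharp spectral multiplier theorem was recently obtained in \cite{HY}. We know of no earlier estimate of the form \eqref{eq:disp} for this operator. We determine the best exponent.

\begin{thm}\label{thm:main}
Let $\opL$ be the sub-Laplacian on the Engel group, and let $\chi\in C_c^\infty((0,\infty))$ be nonzero. There exist $C,c>0$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\|\chi(\sqrt\opL)e^{it\sqrt\opL}\|_{1\to\infty}\le C(1+|t|)^{-1}$ for all $t\in\RR$.
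\item $\|\chi(\sqrt\opL)e^{it\sqrt\opL}\|_{1\to\infty}\ge c|t|^{-1}$ for all sufficiently large $|t|$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
\begin{enumerate}[label=(\roman*)]
\item Let $2<q\le\infty$, $2\le p<\infty$, $1/q+1/p\le1/2$ and $\gamma=7/2-7/p-1/q$. Then
$\|e^{it\sqrt\opL}f\|_{L^q(\RR;L^p(G))}\le C\|\opL^{\gamma/2}f\|_2$.
\item $\|\chi(\sqrt\opL)e^{it\opL}\|_{1\to\infty}\le C(1+|t|)^{-1/2}$ for all $t\in\RR$.
\end{enumerate}
\end{cor}

A partial Fourier transform reduces $\opL$ to the \emph{Montgomery family}
\[
\opH_\alpha=-\partial_\theta^2+(\theta^2/2-\alpha)^2,\qquad \alpha\in\RR,
\]
of operators on $L^2(\RR)$ \cite{Mon}. Denote their eigenvalues by $\lambda_1(\alpha)<\lambda_2(\alpha)<\cdots$. The derivative $\lambda_j'$ plays the role of a group velocity (compare \cite{CL}), so the slowest decay is to be expected where it vanishes. Helffer and L\'eautaud \cite{HL} conjectured the following statement.

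\begin{thm}\label{thm:HL}
For every $j\ge1$, the function $\lambda_j$ has exactly one critical point, and $\lambda_j''>0$ at that point.
\end{thm}

Some comments are in order.
\begin{enumerate}
\item For the minimum of $\lambda_1$, see \cite{PK,Hel}. In \cite{HL} the conjecture is proved for $j=1$, for $j=2$ with numerical assistance, and for all sufficiently large $j$. Our proof covers every $j$ and does not use these results.
\item Theorem \ref{thm:main} needs Theorem \ref{thm:HL} for all $j$. Carried out at a degenerate critical point, the computation of \S\ref{ss:lower} would give a slower decay.
\item Waves on $G$ decay like waves on $\RR^3$, hence faster than on any Heisenberg group. Moreover, unlike on the Heisenberg groups, the Schr\"odinger equation on $G$ is dispersive.
\end{enumerate}

\subsection{Main ingredients of the proof}
The strategy comes from the work of Dall'Ara and Martini \cite{DM} on spectral multipliers for Grushin operators. They split the operator into a family of one-dimensional Schr\"odinger operators and prove estimates that are uniform in both the potential and the energy level: localisation of eigenfunctions, Riesz transform bounds, gap estimates and a virial-type bound. They then sum over the spectrum, using the integrability of an inverse square root singularity. Each of these steps has a counterpart below.

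The potentials in \cite{DM} are single wells, while ours can have two wells. Moreover, an oscillatory integral depends on the curvature of the eigenvalues and not only on their size. Three further points deal with this.
\begin{enumerate}
\item We obtain an exact formula for $\lambda_j''$. The Gaussian transforms of the squared eigenfunction along the real and the imaginary axis solve mutually adjoint third-order equations. Pairing them expresses $\lambda_j''$ as a sum of three terms, which are nonnegative at any critical point with $\lambda_j\ge\alpha^2$.
\item The classical hypervirial identities, applied to a suitable test function, exclude critical points with $\lambda_j<\alpha^2$.
\item In the semiclassical scale $n$, the Plancherel measure leaves room for any loss smaller than $n^3$. We lose $n^{5/2}$, so crude gap estimates suffice, even at the top of the barrier.
\end{enumerate}

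\subsection{Open questions}
We do not claim that the range in Corollary \ref{cor:main}(i) or the exponent in Corollary \ref{cor:main}(ii) is optimal. The optimal Strichartz range should also depend on curvature away from the critical points. For filiform groups of step at least four, the potentials depend on several shape parameters, and we know no analogue of Theorem \ref{thm:HL}.

\subsection{Structure of the paper}
Theorem \ref{thm:HL} is proved in Section \ref{s:mont}, apart from one case concerning $\lambda_2$, which is left to the Appendix. Section \ref{s:resc} contains the uniform estimates for rescaled operators. In Section \ref{s:wave} we estimate the wave kernel and prove Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$ for a constant $C$ that depends at most on fixed cutoff functions and exponents. We write $X\simeq Y$ if $X\lesssim Y\lesssim X$. The measure of a set $Z\subseteq\RR$ is $|Z|$.

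\section{Analysis of the Montgomery family}\label{s:mont}

Fix $j$, write $\lambda=\lambda_j(\alpha)$, and let $u=u_j(\cdot\,;\alpha)$ be a real normalised eigenfunction. We use the following standard facts \cite{Kato,Olv}. The eigenvalue $\lambda$ is simple and analytic in $\alpha$. The function $u$ is entire in $\theta$, has $j-1$ real zeros, and has the parity of $j-1$. It can be chosen to depend smoothly on $\alpha$ with values in the Schwartz class.

Set
\[
A=\theta^2/2-\alpha,\qquad \av{f}=\int_\RR fu^2\,d\theta,\qquad m=\av{\theta^2/2},\qquad E=\lambda-\alpha^2 .
\]
A dot denotes differentiation in $\alpha$. First-order perturbation theory gives
\begin{equation}\label{eq:FH}
\lambda'=-2\av{A}=2\alpha-2m,\qquad \dot E=-2m .
\end{equation}
Define
\[
\opD g=\tfrac12g'''+2(\lambda-A^2)g'-2\theta Ag .
\]
The $\theta$-derivative of $gu'^2-g'uu'+(\frac12g''+(\lambda-A^2)g)u^2$ is $(\opD g)u^2$, and $u(0)u'(0)=0$. Hence, for every $g$ on $[0,\infty)$ that is $C^2$ and piecewise $C^3$, with polynomially bounded derivatives,
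\begin{equation}\label{eq:hyper}
\int_0^\infty(\opD g)u^2\,d\theta=-g(0)\bigl(u'(0)^2+Eu(0)^2\bigr)-\tfrac12g''(0)u(0)^2 .
\end{equation}
In particular $\av{\opD g}=0$ when $g$ is smooth and odd. The choice $g=\theta$ gives the virial identity
\begin{equation}\label{eq:virial}
\alpha\lambda'=3\av{A^2}-\lambda .
\end{equation}

The next two propositions treat energies above and below the height $\alpha^2$ of the barrier.

\begin{prp}[convexity]\label{prp:convex}
If $\alpha>0$, $\lambda\ge\alpha^2$ and $3m\le4\alpha$, then
\[
\lambda''\ge\frac{2m}{5\alpha}\,\bigl\langle 1-e^{-\sqrt\alpha\,\theta^2/2}\bigr\rangle>0 .
\]
\end{prp}

\begin{prp}[monotonicity]\label{prp:mono}
If $\alpha>0$, $\lambda\le\alpha^2$ and $\alpha\lambda\ge11/2$, then
\[
\lambda'\ge\frac{\lambda}{400\,\alpha}.
\]
\end{prp}

\subsection{A formula for the second derivative}
Let $v(\sigma)=u(i\sigma)$ if $u$ is even, and $v(\sigma)=-iu(i\sigma)$ if $u$ is odd. Then $v$ is real on $\RR$ and satisfies
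\[
v''=(\lambda-\tilde A^2)v,\qquad \tilde A=\sigma^2/2+\alpha .
\]
The Liouville--Green approximation \cite[Chapter 6]{Olv} gives $v=O(|\sigma|^{-1})$ and $v'=O(|\sigma|)$ at infinity. In particular $v\in L^2(\RR)$. For $s\ge0$ define
\[
R(s)=\int_\RR e^{-s\theta^2/2}u^2\,d\theta,\qquad M(s)=\int_\RR e^{-s\sigma^2/2}v^2\,d\sigma .
\]
With primes denoting derivatives in $s>0$, put
\[
N=RM,\qquad W=R'M-RM',\qquad P=R''M-2R'M'+RM'' .
\]
Then $N>0$, $N'<0$, and
\[
P(s)=\tfrac14\iint(\theta^2-\sigma^2)^2e^{-s(\theta^2+\sigma^2)/2}u(\theta)^2v(\sigma)^2\,d\theta\,d\sigma\ge0 .
\]

\begin{lem}\label{lem:formula}
Let $\alpha>0$ and $\kappa(s)=m/(s^2+4\alpha)$. Then
\begin{equation}\label{eq:formula}
\tfrac12M(0)\,\lambda''=\int_0^\infty\Bigl(s(1-3\kappa)P+4Es\kappa N-(\kappa-s\kappa')N'\Bigr)\,ds .
\end{equation}
\end{lem}

\begin{proof}
\emph{The two equations.} Let $\xi=\theta^2/2$. Then $\opD(\theta e^{-s\xi})$ equals $e^{-s\xi}$ times
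\[
4s\xi^3-(2s^3+8\alpha s+6)\xi^2+(6s^2+8\alpha-4Es)\xi+2E-\tfrac32s .
\]
By \eqref{eq:hyper} we get $\opT R=0$, where
\[
\opT=-4s\,\partial_s^3-(2s^3+8\alpha s+6)\,\partial_s^2-(6s^2+8\alpha-4Es)\,\partial_s+2E-\tfrac32s .
\]
The same argument applies to $v$, with the test function $\sigma e^{-s\sigma^2/2}$ and with $\opD$ replaced by $\frac12\partial_\sigma^3+2(\tilde A^2-\lambda)\partial_\sigma+2\sigma\tilde A$. It gives
\[
4sM'''-(2s^3+8\alpha s-6)M''-(6s^2+8\alpha+4Es)M'-(2E+\tfrac32s)M=0 .
\]
The operator acting on $M$ here is the formal adjoint of $\opT$. Therefore $M\,\opT f=\Con[f]'$ for every smooth $f$, where
\begin{multline*}
\Con[f]=-4s(f''M-f'M'+fM'')-2(fM)'\\
-2s(s^2+4\alpha)(f'M-fM')+4EsfM .
\end{multline*}

\emph{Boundary values.} Each $f\in\{R,\dot R,M\}$ has an expansion
\[
f\sim s^{-1/2}(f_0+f_1s^{-1}+\cdots)\qquad (s\to\infty),
\]
which may be differentiated term by term. Since $f'M-fM'=(f_0M_1-f_1M_0)s^{-3}+O(s^{-4})$, we find
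\[
\Con[f](\infty)=2(f_1M_0-f_0M_1)+4Ef_0M_0 .
\]
If $u$ is odd, then $R_0=\dot R_0=M_0=0$. If $u$ is even, then $u''(0)=-Eu(0)$ and $v''(0)=Ev(0)$, so
\[
R_1=-ER_0,\qquad M_1=EM_0,\qquad \dot R_1=-E\dot R_0+2mR_0 .
\]
In both cases,
\[
\Con[R](\infty)=0,\qquad \Con[\dot R](\infty)=4mR_0M_0 .
\]
As $s\to0$, dominated convergence gives $sM'\to0$ and $s^2M''\to0$. Also $\dot R(0)=0$ and $\dot R'(0)=-\dot m$. Hence $\Con[\dot R](0^+)=2\dot mM(0)$.

\emph{First identity.} Since $\opT R=0$, the function $\Con[R]$ is constant, and so it vanishes identically. Using $R''M-R'M'+RM''=\frac34P+\frac14N''$, we can write this as
\begin{equation}\label{eq:first}
2s(s^2+4\alpha)W=4EsN-2N'-sN''-3sP .
\end{equation}

\emph{Second identity.} Differentiating $\opT R=0$ in $\alpha$ and using \eqref{eq:FH}, we obtain $\opT\dot R=8(sR')'+4m(2sR'+R)$. Thus
\[
\Con[\dot R]'=8(sR'M)'-8sR'M'+4m\,sW+4m(sN)' .
\]
Integrate over $(0,\infty)$. The function $sR'M$ vanishes at both ends, and $sN$ goes from $0$ to $R_0M_0$. The terms $4mR_0M_0$ cancel, leaving
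\[
\dot m\,M(0)=\int_0^\infty s(4R'M'-2mW)\,ds .
\]
Now $\lambda''/2=1-\dot m$, $M(0)=N(0)=\int_0^\infty sN''\,ds$, and $N''-4R'M'=P$. Therefore
\begin{equation}\label{eq:second}
\tfrac12M(0)\,\lambda''=\int_0^\infty s(P+2mW)\,ds .
\end{equation}
To conclude, substitute \eqref{eq:first} into \eqref{eq:second}, and integrate the term $-s\kappa N''$ by parts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:convex}]
The hypotheses give $3\kappa\le1$ and $E\ge0$, and clearly $\kappa'\le0$. So the three terms in \eqref{eq:formula} are nonnegative. On $[0,\sqrt\alpha]$ we have $\kappa\ge m/(5\alpha)$. The third term alone therefore gives
\[
\tfrac12M(0)\lambda''\ge\frac{m}{5\alpha}\bigl(N(0)-N(\sqrt\alpha)\bigr)\ge\frac{m}{5\alpha}M(0)\bigl(1-R(\sqrt\alpha)\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prp:mono}}
Let $\theta_0=\sqrt{2\alpha}$, $w=|\theta|/\theta_0$, $\Lambda=\lambda/\alpha^2$ and $\epsilon=\alpha^{-3}$. The hypotheses say that $\Lambda\le1$ and $\epsilon\le2\Lambda/11$. For $\theta\ge0$ take
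\[
g=\frac{1}{\theta_0}\Bigl(\frac1{1+w}-(1-w)_+^3\Bigr).
\]
Then $g(0)=0$ and $g''(0)<0$, so the right-hand side of \eqref{eq:hyper} is nonnegative. A direct computation gives $A+\opD g=\alpha\Psi(w)$, where
\begin{multline*}
\Psi(w)=-\frac{\Lambda}{(1+w)^2}-\frac{3\epsilon}{4(1+w)^4}\\
+\mathbf 1_{\{w<1\}}\Bigl(3\Lambda(1-w)^2-(1-w)^4(1+w)(3+5w)+\frac{3\epsilon}4\Bigr).
\end{multline*}
It follows that $\av A\le\alpha\av\Psi$. We claim that
\begin{equation}\label{eq:Psi}
\Psi(w)\le-\frac{\Lambda}{200\,(1+w)^2}.
\end{equation}

This is clear for $w\ge1$. For $w<1$, the term $-(1-w)^4(1+w)(3+5w)$ can only increase when multiplied by $\Lambda$. The two terms containing $\epsilon$ add up to at most $\frac34\cdot\frac{15}{16}\epsilon$. Hence
\[
\Psi/\Lambda\le-(1+w)^{-2}+\tfrac{45}{352}+w(1-w)^2(-2+8w+2w^2-5w^3).
\]
The last bracket equals $4w+\frac2{27}-(w-\frac23)^2(5w+\frac{14}3)$, and $w(1-w)^2\le\frac4{27}$. Since $\frac{45}{352}+\frac8{729}<0.139$, we get
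\[
(1+w)^2\,\Psi/\Lambda\le-1+4w^2(1-w^2)^2+0.139\,(1+w)^2 .
\]
The function $4w^2(1-w^2)^2$ attains its maximum $16/27$ at $w=1/\sqrt3$, and decreases from there to $w=1$. On the intervals $[0,0.7]$, $[0.7,0.85]$ and $[0.85,1]$, the last two terms are therefore bounded respectively by
\[
0.5926+0.4018,\qquad 0.510+0.476,\qquad 0.223+0.556 .
\]
Each sum is less than $0.995$, and \eqref{eq:Psi} follows.

In particular $\av A<0$, which means $\av{w^2}<1$. Jensen's inequality then gives $\av{(1+w)^{-2}}\ge1/4$. So $\av A\le-\lambda/(800\alpha)$, and we conclude by \eqref{eq:FH}. \qed

\subsection{Proof of Theorem \ref{thm:HL}}
The set $\{A^2\le2\lambda\}$ carries at least half of the mass of $u^2$, and $\|u\|_\infty^2\le\|u'\|_2\le\sqrt\lambda$. If $\lambda$ stayed bounded along a sequence with $|\alpha|\to\infty$, the measure of that set would tend to zero, which is impossible. So $\lambda\to\infty$ as $|\alpha|\to\infty$, and a critical point exists. It is unique as soon as $\lambda''>0$ at every critical point.

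At a critical point, \eqref{eq:FH} gives $\alpha=m>0$. By Proposition \ref{prp:convex} it suffices to show that $\lambda\ge\alpha^2$ there. Suppose that $\lambda<\alpha^2$.

\emph{Odd $j$.} Here $u'(0)=0$. Since $(\theta-\theta_0)A\ge0$ for $\theta\geq0$, the choice $g=1$ in \eqref{eq:hyper} gives
\[
\theta_0\int_0^\infty Au^2<\int_0^\infty\theta Au^2=\tfrac12Eu(0)^2<0 .
\]
Hence $\lambda'>0$, a contradiction.

\emph{Even $j\ge4$.} Here $u$ vanishes at $0$ and at some $\theta_1>0$, and $|u|$ has a local maximum at some $\theta_2>\theta_1$. At that maximum $A^2\le\lambda<\alpha^2$, so $\theta_2<2\sqrt\alpha$. Sturm comparison with $f''+\lambda f=0$ gives
\[
\theta_1\ge\pi/\sqrt\lambda,\qquad \theta_2-\theta_1\ge\pi/(2\sqrt\lambda).
\]
Thus $\alpha\lambda>9\pi^2/16>11/2$, and Proposition \ref{prp:mono} gives a contradiction.

\emph{The case $j=2$.} By Proposition \ref{prp:mono} we may assume that $\alpha\lambda<11/2$. This is excluded in the Appendix. \qed

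\section{Rescaled families of Schr\"odinger operators}\label{s:resc}

Let $\rho\in2^{\mathbb Z}$, $b\in\{1,2,4,\dots\}$ and $j\ge1$. Set
\[
n=\rho^{-3/2}b^{-1/2},\qquad \ell=(\rho b)^{-1/2}.
\]
The substitution $\theta=\ell z$, $\alpha=\beta/\rho$ turns $\rho^2\opH_\alpha$ into
\[
H_\beta=-n^{-2}\partial_z^2+V,\qquad V=p^2,\qquad p(z)=\frac{z^2}{2b}-\beta .
\]
Its $j$th eigenvalue is $e(\beta)=\rho^2\lambda_j(\beta/\rho)$. Let $\varphi=\varphi(z;\beta)$ be the corresponding normalised eigenfunction, and put
\[
\tau=\sqrt e,\qquad \nu=\|\partial_z\varphi\|_2 .
\]
Primes on $\varphi$, $p$ and $V$ refer to $z$, and primes on $e$ and $\tau$ refer to $\beta$.

Let $J_1=(-\infty,2]$, and $J_b=[b/2,2b]$ for $b\ge2$. Define
\[
\Omega=\Omega_{\rho,b,j}=\{\beta\in J_b: 1/4\le\tau(\beta)\le4\}.
\]
We call $(\rho,b,j)$ \emph{active} if $\Omega$ is nonempty. By Theorem \ref{thm:HL}, $\Omega$ is a union of at most two compact intervals. Since $e\ge\beta^2$ when $\beta\le0$, we have $|\beta|\le4b$ on $\Omega$.

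For $\beta\in\Omega$, let $\Well=\{z:|p(z)|\le6\}$, and let $d(z)$ be the distance from $z$ to $\Well$. The following facts are immediate from the form of $p$. The set $\Well$ has at most two components, and
\begin{equation}\label{eq:geom}
|\Well|\lesssim1,\qquad |p|\lesssim(1+d)^2,\qquad |V''|=|6p+4\beta|/b\lesssim1+|p| .
\end{equation}
If $b\ge32$, then $|z|\ge3b/4$ and $|p'|\simeq1$ on $\Well$.

The constants in the next three propositions are independent of $\rho$, $b$, $j$ and $\beta\in\Omega$.

\begin{prp}[localisation]\label{prp:loc}
We have $1\lesssim\nu\lesssim n$ and $j\lesssim n$. For each fixed $k\geq0$,
\[
\|(1+d)^k\varphi\|_2\lesssim1,\qquad \|(1+d)^k\varphi'\|_2\lesssim\nu,\qquad \|(1+d)^k\varphi''\|_2\lesssim n\nu .
\]
The $L^1$ norms of $\varphi$, $\varphi'$, $\varphi''$ obey the same three bounds, and
\[
\|\varphi\|_\infty\lesssim\nu^{1/2},\qquad\|\varphi'\|_\infty\lesssim n^{1/2}\nu,\qquad\|\varphi''\|_\infty\lesssim n^{5/2}.
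\]
\end{prp}

\begin{prp}[dependence on the parameter]\label{prp:par}
We have
\begin{equation}\label{eq:sigma}
\frac{d}{d\beta}\,\frac\beta\tau=\frac{3\nu^2}{2n^2\tau^3}.
\end{equation}
Moreover, for $k=0,1,2$,
\[
\|\partial_\beta^k\varphi\|_2+n^{-1}\|(1+|p|)\,\partial_z\partial_\beta^k\varphi\|_2\lesssim n^{2k},\qquad |\tau^{(k+1)}|\lesssim n^{2k}/b .
\]
\end{prp}

\begin{prp}[slope and curvature]\label{prp:curv}
There are absolute constants $b_0,c_1>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $b\ge b_0$, then $\tau'\gtrsim1/b$.
\item If $b<b_0$ and $|\tau'|\le c_1$, then $\tau''\ge c_1$.
\end{enumerate}
\end{prp}

\subsection{Proof of Proposition \ref{prp:loc}}
Since $\int V\varphi^2\le e\le16$, the mass of $\varphi^2$ outside $\Well$ is at most $4/9$. Hence
\[
1\lesssim\|\varphi\|_\infty^2\le\nu\le4n .
\]
By Sturm comparison, $\varphi$ has $O(n)$ zeros in $\Well$, and at most one zero in each component of the complement. So $j\lesssim n$.

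Next, apply Agmon's identity
\[
\int n^{-2}\,|(e^{nd}\varphi)'|^2+\bigl(V-\tau^2-|d'|^2\bigr)e^{2nd}\varphi^2\,dz=0 .
\]
The bracket is at least $19$ outside $\Well$, and at least $-16$ on $\Well$, where $d=0$. Therefore
\[
\|e^{nd}\varphi\|_2+n^{-1}\|e^{nd}\varphi'\|_2\lesssim1 .
\]
Combined with $\varphi''=n^2(V-e)\varphi$ and \eqref{eq:geom}, this shows that $(1+d)^k\varphi^{(i)}$ has norm $O(1)$ in $L^2(\{d\ge1\})$ for $i\le2$. The weighted bounds now follow from the unweighted ones, and the only one left to check is
\[
\|\varphi''\|_2^2=n^2\int(e-V)\varphi'^2+\frac{n^2}2\int V''\varphi^2\lesssim n^2\nu^2 .
\]
The $L^1$ bounds follow from $\int(1+d)^{-2}\lesssim1$. For the $L^\infty$ bounds, apply $\|f\|_\infty^2\le\|f\|_2\|f'\|_2$ to $\varphi$, $\varphi'$ and $(V-e)\varphi$. \qed

\subsection{A gap estimate and the proof of Proposition \ref{prp:par}}
Even and odd eigenvalues can be exponentially close. Within one parity class this does not happen.

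\begin{lem}\label{lem:gap}
Let $\beta\in\Omega$. If $\tilde e\ne e$ is an eigenvalue of $H_\beta$ whose eigenfunction $\tilde\varphi$ has the same parity as $\varphi$, then $|\tilde e-e|\gtrsim n^{-2}$.
\end{lem}

\begin{proof}
We may assume that $\Delta=|\tilde e-e|\le1$. Normalise $\tilde\varphi$. Integrating the derivative of the Wronskian gives $|\varphi'\tilde\varphi-\varphi\tilde\varphi'|\le n^2\Delta$ everywhere.

Let $z_*$ be the minimum point of $V$ on $[0,\infty)$. At $z_*$, the matrix with columns $(\varphi,\varphi'/n)$ and $(\tilde\varphi,\tilde\varphi'/n)$ has determinant at most $n\Delta$ in absolute value. So there is a real linear combination $w$ of $\varphi$ and $\tilde\varphi$ such that
\[
\|w\|_2=1,\qquad w(z_*)^2+n^{-2}w'(z_*)^2\le n\Delta .
\]
Put $f=(H_\beta-e)w$. Then $\|f\|_2\le\Delta$ and $\|w'\|_2\lesssim n$.

The energy $\mathcal E=n^{-2}w'^2+(e-V)w^2$ is even, and $\mathcal E'=-V'w^2-2fw'$. Since $V$ decreases on $[0,z_*]$ and increases on $[z_*,\infty)$, we obtain
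\[
\mathcal E\le\mathcal E(z_*)+2\|f\|_2\|w'\|_2\lesssim n\Delta\qquad\text{on }\RR .
\]
Integration over $\{V<e\}\subseteq\Well$ gives $\int(e-V)_+w^2\lesssim n\Delta$. We also have $n^{-2}\|w'\|_2^2+\int(V-e)w^2=\int fw\le\Delta$. Hence
\[
n^{-2}\|w'\|_2^2+\int|V-e|\,w^2\lesssim n\Delta .
\]

Let $Z=\{|V-e|\le\min(1,1/n)\}$. Then $Z\subseteq\Well$, and $p=\pm\tau+O(1/n)$ on $Z$. For $b<32$ we have $p''\simeq1$, and for $b\ge32$ we have $|p'|\simeq1$ on $\Well$. In both cases $|Z|\lesssim n^{-1/2}$. Splitting $\|w\|_2^2$ between $Z$ and its complement, we get
\[
1\lesssim n\int|V-e|\,w^2+n^{-1/2}\|w'\|_2\lesssim n^2\Delta+(n^2\Delta)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:par}]
After rescaling, \eqref{eq:FH} and \eqref{eq:virial} read
\begin{equation}\label{eq:resc}
e'=-2\int p\varphi^2,\qquad \beta e'=3\int p^2\varphi^2-e .
\end{equation}
Thus $2e-\beta e'=3\nu^2/n^2$, which is \eqref{eq:sigma}.

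Let $\|f\|_*=\|f\|_2+\|H_\beta f\|_2$. Integration by parts gives
\[
\|H_\beta f\|_2^2=n^{-4}\|f''\|_2^2+\|p^2f\|_2^2+2n^{-2}\|pf'\|_2^2-n^{-2}\int V''|f|^2 .
\]
By \eqref{eq:geom} and $n\gtrsim1$, it follows that
\begin{equation}\label{eq:riesz}
\|(1+p^2)f\|_2+n^{-1}\|(1+|p|)f'\|_2\lesssim\|f\|_* .
\end{equation}

Restrict to functions with the parity of $\varphi$. By Lemma \ref{lem:gap}, there is a circle of radius $\simeq n^{-2}$ about $e$ that encloses no other eigenvalue, and on which the resolvent has norm $O(n^2)$ from $L^2$ to $\|\cdot\|_*$. The perturbation $H_{\beta+\zeta}-H_\beta=-2\zeta p+\zeta^2$ has norm $O(|\zeta|)$ from $\|\cdot\|_*$ to $L^2$. The Neumann series for the spectral projection \cite[Chapter VII]{Kato} then shows that $e$ and $\varphi$ extend holomorphically to a disc $|\zeta|\le cn^{-2}$, with $c$ a small absolute constant. On this disc,
\[
\|\varphi\|_*\lesssim1,\qquad |e(\beta+\zeta)-e(\beta)|\le1/32 .
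\]
The identities \eqref{eq:resc} persist on the disc, so $|\tau'|\lesssim1/b$ there. Cauchy's estimates and \eqref{eq:riesz} complete the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prp:curv}}
For large $b$ we have $\beta\ge\tau$, that is, $\alpha^2\ge\lambda$. Also $\alpha\lambda=\beta e\,n^2b\gtrsim b^2$. So for $b\ge b_0$, Proposition \ref{prp:mono} gives $e'\ge e/(400\beta)$. This proves (i).

Now let $b<b_0$. Since $\tau''=e''/(2\tau)-e'^2/(4\tau^3)$, it is enough to show that $e''\gtrsim1$ whenever $|e'|\le c$, for a small constant $c$.

By \eqref{eq:resc}, $\int p^2\varphi^2\gtrsim1$ if $c$ is small. Since $\int p^4\varphi^2\lesssim1$, H\"older's inequality gives $\int|p|\varphi^2\gtrsim1$. But
\[
\int|p|\varphi^2\le\rho m+|\beta|,\qquad 0<\rho m=\beta-e'/2 .
\]
For small $c$ we conclude that $\rho m\simeq\beta\simeq1$ and $3m\le4\alpha$. In particular
\[
m\simeq\alpha\simeq\sqrt\lambda\simeq1/\rho .
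\]

Suppose that $\rho$ is smaller than a suitable constant $\rho_0$, so that $\alpha\lambda\ge11/2$. If $\lambda\le\alpha^2$, Proposition \ref{prp:mono} would give $e'\gtrsim1$, which is false for small $c$. So Proposition \ref{prp:convex} applies. We have $\av{\theta^4}\lesssim m^2$, so by the Paley--Zygmund inequality the set $\{\theta^2\ge m\}$ carries a fixed fraction of the mass of $u^2$. Since $\sqrt\alpha\,m\gtrsim1$, we obtain $e''=\lambda''\gtrsim1$.

Finally, because $1\le j\lesssim n$, only finitely many active triples have $b<b_0$ and $\rho\ge\rho_0$. For these, (ii) follows from Theorem \ref{thm:HL} and the compactness of $\Omega$. \qed

\section{Analysis of the wave kernel and proof of Theorem \ref{thm:main}}\label{s:wave}

\subsection{Preliminaries}\label{ss:prelim}
By a partition of unity and the dilations of $G$, it is enough to prove Theorem \ref{thm:main}(i) when $\chi$ is supported in $[1/2,2]$. By complex conjugation we may take $t\ge0$. The operator $\chi(\sqrt\opL)e^{it\sqrt\opL}$ is left-invariant. Its $L^1\to L^\infty$ norm is therefore $\|K_t\|_\infty$, where $K_t(x,y)$ is its integral kernel at the pair of points $((x,y),0)$.

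The Fourier transform in $y$ turns $\opL$ into
\[
\opL_\eta=-\partial_x^2+(\eta_1+\eta_2x+\eta_3x^2/2)^2,\qquad \eta\in\RR^3,
\]
and $\opL_{-\eta}=\opL_\eta$. On the half-space $\eta_3>0$ we use the coordinates
\begin{equation}\label{eq:coord}
\eta=\bigl(r(\theta^2/2-\alpha),\,r^2\theta,\,r^3\bigr),\qquad d\eta=3r^5\,d\theta\,dr\,d\alpha .
\end{equation}
Then $\opL_\eta$ has eigenvalues $r^2\lambda_j(\alpha)$ and normalised eigenfunctions $r^{1/2}u_j(\theta+rx;\alpha)$. Consequently
\[
K_t(x,y)=3(2\pi)^{-3}\bigl(K_t^+(x,y)+K_t^+(x,-y)\bigr),
\]
where
\begin{multline*}
K_t^+(x,y)=\sum_{j\ge1}\iiint\chi(r\sqrt{\lambda_j})\,u_j(\theta+rx)\,u_j(\theta)\\
\times e^{i(tr\sqrt{\lambda_j}+y_1r(\theta^2/2-\alpha)+y_2r^2\theta+y_3r^3)}\,r^6\,d\theta\,dr\,d\alpha .
\end{multline*}

Choose $\phi\in C_c^\infty$, supported in $[1/2,2]$, with $\sum_{\rho\in2^{\mathbb Z}}\phi(\cdot/\rho)=1$ on $(0,\infty)$. Let $\phi_b=\phi(\cdot/b)$ for $b\ge2$, and $\phi_1=1-\sum_{b\ge2}\phi_b$. Insert the factors $\phi(r/\rho)\phi_b(\rho\alpha)$, replace $r$ by $\rho r$, and rescale as in Section \ref{s:resc}. Since $\rho^6=n^{-4}b^{-2}$, this gives
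\begin{equation}\label{eq:sum}
K_t^+(x,y)=\sum_{(\rho,b,j)\text{ active}}n^{-4}b^{-2}\,I_{\rho,b,j}\bigl(\rho x/\ell,\,y_1,\,\rho^2\ell y_2,\,\rho^3y_3\bigr).
\end{equation}
Here
\[
I_{\rho,b,j}(x,y)=\iiint a(r,\beta)\,\varphi(z+rx)\,\varphi(z)\,e^{i\Phi}\,dz\,dr\,d\beta,
\]
the amplitude $a=r^6\phi(r)\phi_b(\beta)\chi(r\tau(\beta))$ is supported in $[1/2,2]\times\Omega$, and
\[
\Phi=rg(\beta)+\frac{y_1}{2b}\,rz^2+y_2r^2z+y_3r^3,\qquad g(\beta)=t\tau(\beta)-y_1\beta .
\]
Note that $y_1$ is not rescaled. We write $I=I_{\rho,b,j}(x,y)$.

The Cauchy--Schwarz inequality gives the trivial bound
\begin{equation}\label{eq:trivial}
|I|\lesssim b .
\end{equation}
For given $(\rho,b)$, the number of active triples is $O(n)$, and it is zero unless $n\gtrsim1$. So \eqref{eq:sum} converges absolutely, and $\|K_t\|_\infty\lesssim1$. From now on we assume $t\ge1$.

The decay comes from the next two propositions, which are uniform in $x$, $y_2$ and $y_3$.

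\begin{prp}\label{prp:fast}
If $y_1\ne0$, then $|I|\lesssim n^{5/2}b/|y_1|$.
\end{prp}

\begin{prp}\label{prp:slow}
There is an absolute constant $c_0>0$ such that, if $b|y_1|\le c_0t$, then
\[
|I|\lesssim\begin{cases}b\,(n^2b/t)^2,&b\ge b_0,\\ n^{5/2}/t,&b<b_0.\end{cases}
\]
\end{prp}

Both proofs use the following bound. For all real $g,h$ and all intervals $J\subseteq[1/2,2]$,
\begin{equation}\label{eq:cubic}
\Bigl|\int_Je^{i(gr+hr^3)}\,dr\Bigr|\lesssim|g|^{-1/2}.
\end{equation}
It follows from van der Corput's lemma \cite[Chapter VIII]{Ste}. One uses the second derivative if $|h|\ge|g|/24$, and otherwise the first derivative together with the trivial bound.

\subsection{Proof of Proposition \ref{prp:fast}}
Let $Y=|y_1|/b$. The substitution $v=r^{1/2}(z+rby_2/y_1)$ separates the variables in the phase:
\[
\Phi=rg(\beta)+hr^3+\frac{y_1}{2b}v^2,\qquad h=y_3-\frac{by_2^2}{2y_1}.
\]
The product of eigenfunctions becomes
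\[
F(r,v)=\varphi(z_1)\varphi(z_2),\qquad z_i=r^{-1/2}v+rx_i,
\]
where $x_1,x_2$ are real constants. The Jacobian $r^{-1/2}$ is absorbed into $a$.

\begin{lem}\label{lem:band}
For $\beta\in\Omega$, $S\ge1$ and $k\le2$,
\[
\int_{1/2}^2\int_{|v|\le S}|\partial_v^kF|\,dv\,dr\lesssim n^{5/2}S/b .
\]
\end{lem}

\begin{proof}
We must bound the integral of $|\varphi^{(k_1)}(z_1)\varphi^{(k_2)}(z_2)|$ when $k_1+k_2\le2$. We use Proposition \ref{prp:loc} throughout. If $b\le100S$, the Cauchy--Schwarz inequality in $v$ gives $O(n^2)$, which suffices. So let $b>100S$.

If $|x_2|\ge b/8$, then $|\partial_rz_2|\ge b/10$. Integrating in $r$ first, we get
\[
O\bigl(Sb^{-1}\|\varphi^{(k_1)}\|_\infty\|\varphi^{(k_2)}\|_1\bigr)=O(n^{5/2}S/b).
\]
If $|x_2|<b/8$, then $|z_2|\le b/2$, so $d(z_2)\ge b/4$. The Cauchy--Schwarz inequality in $v$ and the weighted $L^2$ bounds give $O(n^2/b)$.
\end{proof}

Let $S=\max(1,1/Y)$. Take a smooth function $\omega$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Split $I=I_0+I_\infty$ by means of the factors $\omega(v/S)$ and $1-\omega(v/S)$.

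In $I_\infty$ we integrate by parts twice in $v$. We then apply Lemma \ref{lem:band} on dyadic intervals and use $|\Omega|\lesssim b$:
\[
|I_\infty|\lesssim Y^{-2}\sum_{k\le2}\int_\Omega\int_{1/2}^2\int_{|v|\ge S}\frac{|\partial_v^kF|}{v^2}\,dv\,dr\,d\beta
\lesssim\frac{n^{5/2}}{Y^2S}\le\frac{n^{5/2}}Y .
\]
If $Y\le1$, Lemma \ref{lem:band} also gives $|I_0|\lesssim n^{5/2}S=n^{5/2}/Y$.

It remains to bound $I_0$ when $Y>1$, so that $S=1$. Fix $\beta$, and replace each of the two oscillating factors by the derivative of its primitive. By \eqref{eq:cubic} and the boundedness of Fresnel integrals, the integral in $(r,v)$ is at most a constant times
\[
|g(\beta)|^{-1/2}\,Y^{-1/2}\,\|\partial_r\partial_v(a\,\omega F)\|_{L^1(dr\,dv)} .
\]
For fixed $v$, the function $r\mapsto z_i$ has at most two intervals of monotonicity. Hence $\int|\partial_rz_i|\,|f(z_i)|\,dr\le2\|f\|_1$ for every $f$. The terms of $\partial_r\partial_v(a\,\omega F)$ that contain a factor $\partial_rz_i$ therefore contribute at most a constant times
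\[
\|\varphi''\|_1\|\varphi\|_\infty+\|\varphi'\|_1\bigl(\|\varphi'\|_\infty+\|\varphi\|_\infty\bigr)\lesssim n\nu^{3/2}.
\]
The remaining terms contribute $O(\nu)$, by the Cauchy--Schwarz inequality.

Now set $\sigma=\beta/\tau$. Then $|g|\simeq|t-y_1\sigma|$ and $|\sigma|\le16b$. By \eqref{eq:sigma}, $d\sigma\simeq(\nu/n)^2\,d\beta$ on each component of $\Omega$. H\"older's inequality gives
\begin{align*}
|I_0|&\lesssim Y^{-1/2}n^{5/2}\int_\Omega(\nu/n)^{3/2}\,|t-y_1\sigma|^{-1/2}\,d\beta\\
&\lesssim Y^{-1/2}n^{5/2}\,b^{1/4}\Bigl(\int_{|\sigma|\le16b}|t-y_1\sigma|^{-2/3}\,d\sigma\Bigr)^{3/4}\\
&\lesssim Y^{-1/2}n^{5/2}\,b^{1/2}|y_1|^{-1/2}=n^{5/2}/Y .
\end{align*}
Since $1/Y=b/|y_1|$, the proof is complete. \qed

\subsection{Proof of Proposition \ref{prp:slow}}
Suppose first that $b\ge b_0$. If $c_0$ is small, Propositions \ref{prp:curv}(i) and \ref{prp:par} give
\[
g'\gtrsim t/b,\qquad |g''|\lesssim n^2t/b,\qquad|g'''|\lesssim n^4t/b\qquad\text{on }\Omega .
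\]
They also give, for $k\le2$,
\[
\int\bigl|\partial_\beta^k\bigl(a\,\varphi(z+rx)\varphi(z)\bigr)\bigr|\,dz\lesssim n^{2k}.
\]
Since $\partial_\beta\Phi=rg'$, two integrations by parts in $\beta$ yield $|I|\lesssim b(n^2b/t)^2$.

Now let $b<b_0$. By \eqref{eq:trivial}, we may assume that $t\ge n^{5/2}$ and $t^{1/2}\le c_1t/2$. If $c_0$ is small, then $|g|\gtrsim t$ on $\Omega$, and Proposition \ref{prp:curv}(ii) shows that
\begin{equation}\label{eq:dich}
|g'|\le c_1t/2\quad\Longrightarrow\quad g''\ge c_1t .
\end{equation}

Substitute $z=rv$. The phase becomes $\Phi=rg(\beta)+h(v)r^3$ for a real function $h$, and the amplitude becomes
\[
U=r\,a(r,\beta)\,\varphi(r(v+x))\,\varphi(rv).
\]
Since $b$ is bounded, $|z|\lesssim1+|p(z)|$. So Proposition \ref{prp:par} gives, for $k=0,1$ and each $\beta$,
\[
\iint\bigl(|\partial_\beta^kU|+|\partial_r\partial_\beta^kU|\bigr)\,dr\,dv\lesssim n^{2k+1}.
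\]
By \eqref{eq:cubic}, for $k,l\in\{0,1\}$ we obtain
\begin{equation}\label{eq:radial}
\Bigl|\iint r^{-l}\,(\partial_\beta^kU)\,e^{i\Phi}\,dr\,dv\Bigr|\lesssim n^{2k+1}t^{-1/2}.
\end{equation}

Let $\Omega'$ be a component of $\Omega$. By \eqref{eq:dich}, $g'$ can cross the band $[-c_1t/2,c_1t/2]$ only upwards. So the part of $\Omega'$ where $|g'|\le c_1t/2$ is an interval, possibly empty, and $g''\ge c_1t$ on it. The subinterval $\Omega_0$ where $|g'|\le t^{1/2}$ has length $O(t^{-1/2})$. By \eqref{eq:radial}, it contributes $O(n/t)$ to $I$.

The set $\Omega'\setminus\Omega_0$ consists of at most two intervals. Using $|g''|\lesssim n^2t$ outside the band, we find
\[
\int_{\Omega'\setminus\Omega_0}\frac{|g''|}{g'^2}\,d\beta\lesssim t^{-1/2}+\frac{n^2}t,\qquad
\int_{\Omega'\setminus\Omega_0}\frac{d\beta}{|g'|}\lesssim\frac{\log(2+t)}t .
\]
On these intervals we integrate by parts once in $\beta$, using $e^{i\Phi}=(irg')^{-1}\partial_\beta e^{i\Phi}$. We then apply \eqref{eq:radial} to every resulting term, including the boundary terms. Altogether,
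\[
|I|\lesssim n\,t^{-1}+n^3t^{-3/2}\log(2+t)\lesssim t^{-1}\bigl(n+n^3t^{-1/5}\bigr)\lesssim n^{5/2}/t,
\]
because $t\ge n^{5/2}$. \qed

\subsection{Proof of Theorem \ref{thm:main}(i)}
By \eqref{eq:sum} and the bound $j\lesssim n$,
\[
|K_t^+|\lesssim\sum_{\rho,b\,:\,n\gtrsim1}n^{-3}b^{-2}\sup_j|I_{\rho,b,j}| .
\]
As either $\rho$ or $b$ varies with the other fixed, $n$ runs through a geometric progression. We split the sum into three parts.

If $b|y_1|>c_0t$, Proposition \ref{prp:fast} bounds the summand by $n^{-1/2}(b|y_1|)^{-1}$. Summing first in $\rho$ and then in $b$ gives $O(1/t)$.

If $b|y_1|\le c_0t$ and $b<b_0$, Proposition \ref{prp:slow} bounds the summand by $n^{-1/2}/t$. These terms also sum to $O(1/t)$.

In the remaining case, put $X=n^2b/t=\rho^{-3}/t$. By \eqref{eq:trivial} and Proposition \ref{prp:slow}, the summand is at most a constant times
\[
n^{-3}b^{-1}\min(1,X^2)=t^{-1}n^{-1}\min(X^{-1},X).
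\]
Since $X$ depends only on $\rho$ and $t$, we can sum first in $b$ and then in $\rho$. This gives $O(1/t)$ once more. \qed

\subsection{Proof of Theorem \ref{thm:main}(ii)}\label{ss:lower}
Let $\alpha_1$ be the critical point of $\lambda_1$, and let $\mu=\sqrt{\lambda_1(\alpha_1)}$. Choose $r_0>0$ with $\chi(r_0\mu)\ne0$. Let $k(r,\alpha)$ be a bump function supported near $(r_0,\alpha_1)$ and equal to $1$ at that point. Let $\omega(\theta)$ be a nonzero, nonnegative bump function.

In the coordinates \eqref{eq:coord}, define $f$ through its partial Fourier transform
\[
\hat f(x,\eta)=k(r,\alpha)\,\omega(\theta)\,u_1(\theta+rx;\alpha),
\]
extended by zero to $\eta_3\le0$. Then $f$ is a Schwartz function. At the point where $x=y_1=y_2=0$ and $y_3=-t\mu/(3r_0^2)$, the function $\chi(\sqrt\opL)e^{it\sqrt\opL}f$ takes the value
\[
\iint\exp\Bigl(it\Bigl(r\sqrt{\lambda_1(\alpha)}-\frac{\mu r^3}{3r_0^2}\Bigr)\Bigr)\,\tilde k(r,\alpha)\,dr\,d\alpha .
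\]
Here $\tilde k$ is smooth, compactly supported and independent of $t$. Moreover $\tilde k(r_0,\alpha_1)\ne0$, because $u_1$ has no zeros.

The only critical point of the phase is $(r_0,\alpha_1)$. The Hessian there is diagonal, with entries $-2\mu/r_0$ and $r_0\lambda_1''(\alpha_1)/(2\mu)$, and both are nonzero. By stationary phase, the integral has modulus $\simeq|t|^{-1}$ for large $|t|$. Since $f\in L^1(G)$ is fixed, the lower bound follows. \qed

\subsection{Proof of Corollary \ref{cor:main}}
Let $T(t)=\chi(\sqrt\opL)e^{it\sqrt\opL}$. These operators are uniformly bounded on $L^2$, and Theorem \ref{thm:main}(i) gives
\[
\|T(t)T(t')^*\|_{1\to\infty}\lesssim(1+|t-t'|)^{-1}.
\]
Under these two conditions, the theorem of Keel and Tao \cite{KT} states that $\|T(t)f\|_{L^q_tL^p}\lesssim\|f\|_2$ whenever $1/q+1/p\le1/2$ and $(q,p)\ne(2,\infty)$. Dilations give the corresponding estimate at frequency $2^k$, with constant $2^{k\gamma}$. We sum over $k$ by Minkowski's inequality and the Littlewood--Paley inequality for $\opL$ on $L^p(G)$, $1<p<\infty$, which follows from the multiplier theorem in \cite{Chr}. This proves (i).

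For (ii), let $\tilde\chi\in C_c^\infty((0,\infty))$ equal $1$ on the support of $\chi$. Then
\[
\chi(\sqrt\opL)e^{it\opL}=\int_\RR k_t(s)\,\tilde\chi(\sqrt\opL)e^{is\sqrt\opL}\,ds,\qquad
k_t(s)=\frac1{2\pi}\int\chi(\tau)e^{i(t\tau^2-s\tau)}\,d\tau .
\]
We have $|k_t(s)|\lesssim(1+|t|)^{-1/2}$ when $|s|\simeq|t|$, and $|k_t(s)|\lesssim(1+|t|+|s|)^{-2}$ otherwise. Now apply Theorem \ref{thm:main}(i) under the integral. \qed

\section*{Appendix. The second eigenvalue}

We show that $\lambda=\lambda_2$ has no critical point with $\alpha>0$, $\lambda<\alpha^2$ and $\alpha\lambda<11/2$. Suppose that there is one. By \eqref{eq:FH} and \eqref{eq:virial},
\[
\av A=0,\qquad m=\alpha,\qquad \av{A^2}=\lambda/3 .
\]
Since $\opD(\theta^3)=3+12(A+\alpha)(\lambda-A^2)-8A(A+\alpha)^2$, identity \eqref{eq:hyper} gives
\[
\av{A^3}=\tfrac2{15}\alpha\lambda+\tfrac3{20}.
\]
Integration by parts then yields
\[
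\|\theta u'+u/2\|_2^2=\av{\theta^2(\lambda-A^2)}+\tfrac34=\tfrac{16}{15}\alpha\lambda+\tfrac9{20},
\qquad \int Au\,(\theta u'+u/2)=-\alpha .
\]
By the Cauchy--Schwarz inequality, $\frac\lambda3(\frac{16}{15}\alpha\lambda+\frac9{20})\ge\alpha^2$. Equivalently,
\begin{equation}\label{eq:heis}\tag{A.1}
16\lambda^2+\frac{27\lambda}{4\alpha}\ge45\alpha .
\end{equation}
With $\lambda<\alpha^2$, this gives $\alpha^3>153/64$. With $\alpha\lambda<11/2$, it gives $\alpha^3<11.6$. Hence $4/3<\alpha<2.3$.

On the other hand, $\lambda_2$ is the lowest eigenvalue on odd functions. For $\mu>0$, the odd extension of $\theta^{7/4}e^{-9\theta^2/(16\mu)}$ has Rayleigh quotient
\[
Q(\alpha,\mu)=\frac{27}{20\mu}+\frac{4\mu^2}9+(\mu-\alpha)^2 .
\]
The function $Q$ is jointly convex, and
\[
Q(4/3,\,1.225)<1.781,\qquad Q(2.3,\,1.75)<2.436 .
\]
So $\lambda_2\le L$ on $[4/3,2.3]$, where $L$ is the affine function with $L(4/3)=1.781$ and $L(2.3)=2.436$.

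Since $L(0)>0$, the function $16L(\alpha)^2+27L(\alpha)/(4\alpha)-45\alpha$ is convex for $\alpha>0$. It is less than $-0.2$ at $\alpha=4/3$ and less than $-1.4$ at $\alpha=2.3$. It is therefore negative on the whole interval, which contradicts \eqref{eq:heis}. \qed

\begin{thebibliography}{99}

\bibitem{BBGL} H.~Bahouri, D.~Barilari, I.~Gallagher and M.~L\'eautaud, \emph{Spectral summability for the quartic oscillator with applications to the Engel group}, J. Spectr. Theory \textbf{13} (2023).

\bibitem{BFG} H.~Bahouri, C.~Fermanian-Kammerer and I.~Gallagher, \emph{Dispersive estimates for the Schr\"odinger operator on step-2 stratified Lie groups}, Anal. PDE \textbf{9} (2016).

\bibitem{BGX} H.~Bahouri, P.~G\'erard and C.-J.~Xu, \emph{Espaces de Besov et estimations de Strichartz g\'en\'eralis\'ees sur le groupe de Heisenberg}, J. Anal. Math. \textbf{82} (2000).

\bibitem{Ben} L.~Benedetto, preprint on the semiclassical Schr\"odinger equation on the Engel group.

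\bibitem{Chr} M.~Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. \textbf{328} (1991).

\bibitem{CL} Y.~Colin de Verdi\`ere and C.~Letrouit, \emph{Propagation of well-prepared states along Martinet singular geodesics}, J. Spectr. Theory \textbf{12} (2022).

\bibitem{DM} G.~M.~Dall'Ara and A.~Martini, \emph{A robust approach to sharp multiplier theorems for Grushin operators}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem{DH} M.~Del Hierro, \emph{Dispersive and Strichartz estimates on H-type groups}, Studia Math. \textbf{169} (2005).

\bibitem{HY} Z.~Han and Z.~Yang, \emph{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem{Hel} B.~Helffer, \emph{The Montgomery model revisited}, Colloq. Math. \textbf{118} (2010).

\bibitem{HL} B.~Helffer and M.~L\'eautaud, \emph{On critical points of eigenvalues of the Montgomery family of quartic oscillators}, Indiana Univ. Math. J. (2024).

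\bibitem{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, Springer, 1976.

\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem{Mon} R.~Montgomery, \emph{Hearing the zero locus of a magnetic field}, Comm. Math. Phys. \textbf{168} (1995).

\bibitem{Olv} F.~W.~J.~Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.

\bibitem{PK} X.-B.~Pan and K.-H.~Kwek, \emph{Schr\"odinger operators with non-degenerately vanishing magnetic fields in bounded domains}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{Ste} E.~M.~Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
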